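\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumerate}

\newcommand{\Mat}{\operatorname{M}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ctr}{\operatorname{ctr}}
\newcommand{\ls}{\operatorname{l}}
\newcommand{\rs}{\operatorname{r}}
\def\C{\mathbb{C}}
\def\calJ{\mathcal{J}}
\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\def\calU{\mathcal{U}}
\def\calW{\mathcal{W}}
\def\calZ{\mathcal{Z}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\title{Commutators in Murray--von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\calM$ be a von Neumann algebra of type II$_1$, and let $\calU(\calM)$ be the algebra of closed densely defined operators affiliated with it. Kadison and Liu asked whether the Heisenberg relation $XY-YX=1$ can hold in $\calU(\calM)$. We prove that it can, and that in fact every element of $\calU(\calM)$ equals $XY-YX$ for some $Y \in \calU(\calM)$ and some \emph{bounded} $X \in \calM$. We also solve the Heisenberg relation with $\log^+|X|$ and $\log^+|Y|$ in $L^p$ for all $p<1$, which is known to be impossible for $p=1$.
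\end{abstract}

\noindent \emph{AMS Classification:} 46L10, 47B47, 47L60, 15A24

\vskip 2mm
\noindent \emph{Keywords:} commutator; Heisenberg relation; affiliated operator; rank metric

\section{Introduction}

\subsection{The problem}

Throughout, $\calM$ is a finite von Neumann algebra. Murray and von Neumann \cite{MvN} discovered that the closed densely defined operators affiliated with $\calM$ form an associative $*$-algebra, once sums and products are replaced with their closures. We denote this algebra by $\calU(\calM)$, and we write $[X,Y]:=XY-YX$.

A square matrix over a field is a commutator if and only if its trace vanishes \cite{Shoda,AM}. In particular, the Heisenberg relation
\begin{equation}\label{heis}
[X,Y]=1
\end{equation}
has no solution in complex matrices. By the theorem of Wintner and Wielandt \cite{Wintner,Wielandt}, it has none in bounded operators either. When $\calM$ has type II$_1$, the algebra $\calU(\calM)$ escapes both arguments: its elements may be unbounded, and the trace of $\calM$ does not extend to it. Kadison and Liu \cite{KL} raised the following question, also known as the Heisenberg--von Neumann puzzle:
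\begin{center}
If $\calM$ has type II$_1$, does \eqref{heis} have a solution in $\calU(\calM)$?
\end{center}
More generally, one would like to know which elements of $\calU(\calM)$ are commutators.

Kadison and Liu proved that the commutator of two self-adjoint elements of $\calU(\calM)$ is never a non-zero scalar. Further obstructions were found by Ber, Sukochev and Zanin \cite{BSZ} and by Nayak \cite{Nayak}. The one below comes from comparing the Brown measures of $XY$ and $YX$, in the sense of \cite{HS}.

\begin{theo}[see \cite{BSZ,Nayak}]\label{logobstruction}
If $\calM$ is a II$_1$ factor, then \eqref{heis} has no solution in $\calU(\calM)$ for which $\log^+|X|$ and $\log^+|Y|$ are both integrable.
\end{theo}

In the opposite direction, the following is known.

\begin{theo}[Kadison, Liu and Thom \cite{KLT}]\label{twocomm}
If $\calM$ has type II$_1$, then $1$ is a sum of two commutators in $\calU(\calM)$.
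\end{theo}

To our knowledge, the question of a single commutator has remained open. The corresponding problem inside $\calM$, where the trace is an obstruction, is of a different nature; see \cite{FH} and the recent work \cite{Wang}. None of these results is used in our proofs.

\subsection{Main results}

We answer the question of Kadison and Liu for every right-hand side, with one of the two factors bounded.

\begin{theo}\label{main}
Let $\calM$ be a von Neumann algebra of type II$_1$. For every $A \in \calU(\calM)$, there exist $X \in \calM$ and $Y \in \calU(\calM)$ such that $A=XY-YX$.
\end{theo}

The case $A=1$ will follow from a statement on bounded operators.

\begin{theo}\label{volterra}
Every von Neumann algebra of type II$_1$ contains contractions $V$ and $W$ such that
$$WV-VW=V^2 \quad \text{and} \quad \Ker V=\{0\}.$$
\end{theo}

Indeed, $V$ is then invertible in $\calU(\calM)$, and
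\begin{equation}\label{solution}
[V,-V^{-1}WV^{-1}]=V^{-1}W-WV^{-1}=V^{-1}(WV-VW)V^{-1}=1.
\end{equation}
The classical pair with the properties of Theorem \ref{volterra} consists of the Volterra operator and the multiplication by the variable on $L^2[0,1]$. The point is that such a pair also exists in a finite algebra.

\begin{Rem}
Nayak \cite{Nayak} recast the puzzle as the search for an invertible $H \in \calU(\calM)$ that is similar to $H+1$. The operator $V^{-1}$ is similar to all its translates, through invertible elements of $\calM$. Indeed, $\ad_W^k(V)=k!\,V^{k+1}$, where $\ad_W:=[W,-]$. Hence, for $t \in \C$, the operator $G:=e^{tW}Ve^{-tW}=\sum_{k \geq 0} t^kV^{k+1}$ satisfies $(1-tV)G=V$, that is $e^{tW}V^{-1}e^{-tW}=V^{-1}-t$.
\end{Rem}

Our next result shows that the exponent of integrability in Theorem \ref{logobstruction} cannot be lowered. The singular numbers $\mu_t$ are defined in Section \ref{notation}.

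\begin{theo}\label{growth}
There is an absolute constant $C$ with the following property. If $\calM$ has type II$_1$ and $\tau$ is a faithful normal tracial state on it, then \eqref{heis} has a solution in $\calU(\calM)$ such that
$$\forall t \in (0,1), \quad \max\bigl(\mu_t(X),\mu_t(Y)\bigr) \leq (2/t)^{C/t}.$$
In particular, $\log^+|X|$ and $\log^+|Y|$ belong to $L^p(\calM,\tau)$ for all $p \in (0,1)$.
\end{theo}

Finally, let $\calM$ be an arbitrary finite von Neumann algebra. It is the product of an algebra of type II$_1$ and of algebras $\Mat_n(\calZ_n)$, $n \geq 1$, with $\calZ_n$ commutative (some of them may be zero). Thus every $A \in \calU(\calM)$ has a component $A_n \in \Mat_n(\calU(\calZ_n))$ for each $n$.

\begin{cor}\label{finite}
An element $A$ of $\calU(\calM)$ is a commutator if and only if each matrix $A_n$ has trace zero. In that case, the first factor can be taken in $\calM$.
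\end{cor}

\subsection{Additional definitions and notation}\label{notation}

We write $\calU$ for $\calU(\calM)$. The following facts are standard; see \cite{KR} for projections, and \cite{KL,Nelson,FK} for affiliated operators.

\begin{itemize}
\item Every $A \in \calU$ has a polar decomposition $A=u|A|$ with $u \in \calM$. The projections $\rs(A):=u^*u$ and $\ls(A):=uu^*$ are its right and left supports. The element $A$ is invertible in $\calU$ if and only if $\rs(A)=1$.

\item If $(z_i)$ is a family of orthogonal central projections with sum $1$, then $\calU=\prod_i \calU(z_i\calM)$. The family can be chosen so that each $z_i\calM$ has a faithful normal tracial state. The center of $\calU$ consists of the operators affiliated with the center of $\calM$.

\item For a projection $e \in \calM$, one has $e\,\calU e=\calU(e\calM e)$. A system of \textbf{matrix units} is a family $(e_{ij})_{1 \leq i,j \leq n}$ in $\calM$ with $e_{ij}e_{kl}=\delta_{jk}e_{il}$, $e_{ij}^*=e_{ji}$ and $\sum_i e_{ii}=1$. It identifies $\calU$ with $\Mat_n(e_{11}\,\calU e_{11})$, the entries of $A$ being the $e_{1i}Ae_{j1}$.

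\item The center-valued trace of $\calM$ is denoted by $\ctr$. Two projections are equivalent if and only if they have the same image under $\ctr$. If $\calM$ has type II$_1$, then for every projection $f$ and every central $c$ with $0 \leq c \leq \ctr f$, some projection $e \leq f$ satisfies $\ctr e=c$.

\item If $\calM$ has type II$_1$, then so do its non-zero corners, and hence so does the relative commutant of a system of matrix units. Therefore, for every sequence $(n_k)$ of positive integers, $\calM$ contains pairwise commuting unital $*$-subalgebras isomorphic to the $\Mat_{n_k}(\C)$.
\end{itemize}

Assume now that $\calM$ has a faithful normal tracial state $\tau$. For $A \in \calU$ and $t>0$, set
$$\rk A:=\tau(\rs(A)), \qquad \mu_t(A):=\inf\bigl\{\|Ae\| : e \in \calM \text{ a projection}, \ \tau(1-e) \leq t\bigr\}.$$
On a unital copy of $\Mat_n(\C)$, the function $\rk$ is the usual rank divided by $n$. One has $\rk(A+B) \leq \rk A+\rk B$ and $\rk(AB) \leq \min(\rk A,\rk B)$. Thus $\rk(A-B)$ defines a metric, the \textbf{rank metric}, for which the sum and the product are continuous.

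The algebra $\calU$ is complete for the rank metric. Indeed, a Cauchy sequence is Cauchy in measure, so it converges in measure \cite{Nelson}. Moreover the condition $\rk A \leq t$, which reads $\mu_t(A)=0$, is preserved under limits in measure \cite[Lemma 3.4]{FK}.

We can now state a continuous form of the observation behind Shoda's theorem: a matrix with zero diagonal is a commutator with a diagonal first factor.

\begin{lemma}\label{range}
Assume that $\calM$ has a faithful normal tracial state $\tau$, and let $A \in \calU$. Suppose that there are an invertible $S \in \calU$ and countably many orthogonal projections $p_k \in \calM$ with sum $1$ such that $p_kS^{-1}ASp_k=0$ for all $k$. Then $A=[X,Y]$ for some contraction $X \in \calM$ and some $Y \in \calU$.
\end{lemma}

\begin{proof}
For $j \geq 1$, let $g_j$ be the infimum of the spectral projections of $|S|$ and $|(S^{-1})^*|$ for the interval $[0,j]$, and set $g_0:=0$. Then $Sg_j$ and $g_jS^{-1}$ are bounded, $(g_j)$ is non-decreasing and $\tau(g_j) \to 1$. As $\tau(p_k \wedge g_j) \geq \tau(p_k)-\tau(1-g_j)$, each $p_k$ is the sum of the projections $p_k \wedge g_j-p_k \wedge g_{j-1}$. These smaller projections still satisfy the hypothesis. Renumbering them, we may assume that
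$$E_k:=Sp_kS^{-1}=(Sp_k)(p_kS^{-1})$$
is bounded for all $k \geq 1$. The $E_k$ are idempotents, with $E_kE_l=0$ for $k \neq l$ and $E_kAE_k=0$. Moreover, $F_n:=E_1+\cdots+E_n$ tends to $1$ in the rank metric.

Choose distinct positive numbers $\lambda_k$ with $\sum_k \lambda_k\|E_k\| \leq 1$, and set
$$X:=\sum_{k \geq 1} \lambda_kE_k \in \calM, \qquad Y_n:=\sum_{k,l \leq n,\ k \neq l} \frac{E_kAE_l}{\lambda_k-\lambda_l}\cdot$$
As $XE_k=E_kX=\lambda_kE_k$, we have $[X,Y_n]=F_nAF_n$. The difference $Y_n-Y_{n-1}$ lies in $E_n\,\calU+\calU E_n$, so its rank is at most $2\tau(p_n)$. Hence $(Y_n)$ has a limit $Y$ in the rank metric, and $[X,Y]=A$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Proof strategy}\label{strategy}

Our strategy resembles the plan by which de Seguins Pazzis \cite{dSP}, refining the method of Albert and Muckenhoupt, writes a trace zero matrix as a commutator of two matrices from a given hyperplane. One takes a first factor $X$ for which the range of $\ad_X$ is understood, and one moves $A$ into that range by means of bases that start with $x,Ax$, as in the reduction to Hessenberg form. If this fails for all bases, then the operators at hand are locally linearly dependent, and this rigid situation is treated on its own.

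In our setting, projections take the place of vectors.

\begin{Def}
For $A \in \calU$, the pair $(1,A)$ is \textbf{locally linearly dependent} (LLD) when $(1-p)Ap=0$ for every projection $p \in \calM$.
\end{Def}

For a matrix, the changes of bases clear all the diagonal entries but the last one, which carries the trace. In type II$_1$ the last corner can be subdivided, so the process never stops, and the obstruction disappears in the limit. This is carried out in Sections \ref{basic} and \ref{reduction}.

If $(1,A)$ is LLD, then $A$ is central and similarities have no effect. We then need Theorem \ref{volterra}. It is proved in Section \ref{central}, starting from matrix solutions in which $V$ is a direct sum of nilpotent Jordan blocks. We stack many copies of one solution so as to double the size of the blocks, and we make the new entries small by a diagonal conjugation. This last device is classical; Tao \cite{Tao} uses it to produce commutators close to the identity.

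The center of $\calM$ is handled by the following principle. Given $A \in \calU$, call a central projection $z$ \textbf{good} when $zA=[X,Y]$ for some contraction $X \in z\calM$ and some $Y \in z\,\calU$.
\begin{center}
$(*)$ \ If every non-zero central projection dominates a non-zero good one, then $1$ is good.
\end{center}
Indeed, a maximal orthogonal family of non-zero good projections then has sum $1$, and it suffices to take the direct sums of the corresponding factors.

\subsection{The basic lemma}\label{basic}

We start with a version over rings of the classical reduction to zero diagonal (compare \cite{Fillmore}).

\begin{lemma}\label{hessenberg}
Let $R$ be a unital ring and $n \geq 2$. Let $A \in \Mat_n(R)$ have an invertible off-diagonal entry. Then $A$ is similar to a matrix $(b_{ij})$ in which $b_{11}=\cdots=b_{n-1,n-1}=0$ and $b_{n,n-1}=1$.
\end{lemma}

\begin{proof}
Let $(e_1,\dots,e_n)$ be the standard basis of the right module $R^n$. After permuting it, we may assume that $a_{21}$ is invertible. Then $(e_1,Ae_1,e_3,\dots,e_n)$ is a basis, and by passing to it we may assume that $Ae_1=e_2$. This settles the case $n=2$.

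If $n \geq 3$, replace $e_3$ with $e_3+e_1s$, where $s:=1-a_{23}$. The first column is unchanged. Since $A(e_3+e_1s)=Ae_3+e_2s$, the $(2,3)$ entry becomes $1$. Now the $(1,1)$ entry is zero, and the lower right block of size $n-1$ has an invertible off-diagonal entry. We conclude by induction, using a conjugation by a matrix of the form $1 \oplus P$.
\end{proof}

\begin{lemma}\label{basiclemma}
Assume that $\calM$ has type II$_1$ and a faithful normal tracial state $\tau$. Let $A \in \calU$ have an invertible off-diagonal entry with respect to some system of matrix units. Then $A=[X,Y]$ for some contraction $X \in \calM$ and some $Y \in \calU$.
\end{lemma}

\begin{proof}
We construct invertible elements $S_k \in \calU$ and projections $f_0 \geq f_1 \geq \cdots$ such that, with $A_k:=(S_0 \cdots S_k)^{-1}A(S_0\cdots S_k)$ and $f_{-1}:=1$:
\begin{enumerate}[(a)]
\item $f_{k-1}-f_k$ is a finite sum of orthogonal projections $p$ that satisfy $pA_kp=0$;
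\item for some system of $2 \times 2$ matrix units of $f_k\calM f_k$, the $(2,1)$ entry of $f_kA_kf_k$ is $1$;
\item if $k \geq 1$, then $\tau(f_k)=\tau(f_{k-1})/2$, and $S_k-1$ and $S_k^{-1}-1$ belong to $f_{k-1}\,\calU f_{k-1}$.
\end{enumerate}
For $k=0$, apply Lemma \ref{hessenberg} with the given $n \times n$ matrix units, and take $f_0:=e_{n-1,n-1}+e_{nn}$.

Assume that step $k$ is done. Write $f_k\calM f_k=\Mat_2(\calN)$ as in (b). Since $\calN$ has type II$_1$, we can write $\calN=\Mat_2(\calN')$. Then $f_kA_kf_k$ becomes a $4 \times 4$ matrix over $\calU(\calN')$ whose $(3,1)$ entry is $1$. Let $S' \in f_k\,\calU f_k$ be a similarity given by Lemma \ref{hessenberg} for this matrix. Set $S_{k+1}:=S'+(1-f_k)$, and let $f_{k+1}$ be the sum of the last two diagonal matrix units. Conditions (a) to (c) hold at step $k+1$.

By (c), we have $\rk(S_k^{\pm 1}-1) \leq 2^{1-k}$ for $k \geq 1$. Hence the products $S_0 \cdots S_k$ and their inverses converge in the rank metric, to mutually inverse elements $S$ and $S^{-1}$, and $A_k \to S^{-1}AS$. By (c) again, $(1-f_k)A_l(1-f_k)$ does not depend on $l \geq k$. Therefore every projection $p$ from (a) satisfies $pS^{-1}ASp=0$. These projections have sum $1$ because $\tau(f_k) \to 0$, and Lemma \ref{range} applies.
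\end{proof}

\subsection{Reduction to the case when $(1,A)$ is locally linearly dependent}\label{reduction}

\begin{lemma}\label{dichotomy}
Assume that $\calM$ has type II$_1$, and let $A \in \calU$.
\begin{enumerate}[(a)]
\item If $(1,A)$ is LLD, then $A$ is central in $\calU$.
\item Otherwise, there are a non-zero central projection $z$ and a system of matrix units of $z\calM$ for which $zA$ has an invertible off-diagonal entry.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Using both $p$ and $1-p$, we find that $A$ commutes with every projection $p \in \calM$, and then so does $A^*$. The real and imaginary parts of $A$ are thus fixed under conjugation by the unitaries $2p-1$. Their spectral projections commute with all the projections of $\calM$, so they are central. Hence $A$ is affiliated with the center of $\calM$.

(b) Choose a projection $p$ such that $B:=(1-p)Ap \neq 0$. There are an integer $n \geq 2$ and a non-zero central projection $z$ such that $\ctr \rs(B) \geq z/n$. Choose a projection $e \leq \rs(B) \leq p$ with $\ctr e=z/n$; note that $e \leq z$. As $e \leq \rs(B)$, we have $\rs(Be)=e$. Write the polar decomposition $Be=u|Be|$. Then $u^*u=e$, and $f:=uu^*$ satisfies $f \leq (1-p)z$. In particular $e$ and $f$ are orthogonal.

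As $\ctr(z-e-f)=(n-2)z/n$, the projection $z-e-f$ is a sum of $n-2$ orthogonal projections equivalent to $e$. Hence $z\calM$ has a system of $n \times n$ matrix units with $e_{11}=e$ and $e_{21}=u$. The $(2,1)$ entry of $zA$ is
$$u^*Ae=u^*(1-p)Ape=u^*Be=|Be|.$$
Its support is $e$, so it is invertible in $e\,\calU e$.
\end{proof}

\subsection{The case when $(1,A)$ is locally linearly dependent}\label{central}

Here we prove Theorem \ref{volterra}. Let $\calJ$ be the Jordan plane, that is the complex algebra with generators $v,w$ and the relation
$$wv-vw=v^2.$$
It is the Ore extension of $\C[v]$ by the derivation $v^2\frac{d}{dv}$, so the monomials $v^aw^b$ form a basis of it. It is graded by $\deg(v^aw^b)=a+b$. From $wv=v(w+v)$ and $vw=(w-v)v$, we get $\calJ v=v\calJ$. Hence $\calJ v^L=v^L\calJ$ is a two-sided ideal, spanned by the monomials with $a \geq L$. The left ideal $\calJ w^m$ is spanned by those with $b \geq m$.

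For positive integers $L$ and $m$, consider the graded left module
$$T(L,m):=\calJ/(\calJ v^L+\calJ w^m).$$
The monomials with $a<L$ and $b<m$ form a basis of it. On this module, $v$ acts as the direct sum of $m$ nilpotent Jordan blocks of size $L$.

\begin{lemma}\label{filtration}
Let $m \geq L$ and $h \geq 2$. Then $T(2L,hm)$ has a filtration by graded submodules with $2h$ successive quotients, all of dimension $Lm$, of which at least $2h-2$ are isomorphic to $T(L,m)$ as $\calJ$-modules.
\end{lemma}

\begin{proof}
Let $Q_1$ be the image of $\calJ v^L$ in $T(2L,hm)$, and set $Q_0:=T(2L,hm)/Q_1$. For $i \in \{0,1\}$, the module $Q_i$ has the basis $(v^{iL+a}w^b)_{a<L,\ b<hm}$. It suffices to filter each $Q_i$ with $h$ quotients of dimension $Lm$, of which $h-1$ are isomorphic to $T(L,m)$.

Set $P:=\calJ/\calJ v^L$, which has the basis $(v^aw^b)_{a<L,\ b \geq 0}$. Right multiplication by $v^{iL}$ induces a surjective morphism of left modules
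$$\varphi_i : P \longrightarrow Q_i$$
that raises degrees by $iL$. For $d<hm$, the component of degree $d$ of $P$ and the component of degree $d+iL$ of $Q_i$ both have dimension $\min(d+1,L)$. Hence the graded submodule $\Ker \varphi_i$ is concentrated in degrees $\geq hm$. A monomial with $a<L$ and $a+b \geq hm$ satisfies $b>hm-L \geq (h-1)m$. Therefore
$$\Ker \varphi_i \subset Pw^{(h-1)m}.$$
It follows that, in the chain
$$Q_i=\varphi_i(P) \supset \varphi_i(Pw^m) \supset \cdots \supset \varphi_i(Pw^{(h-1)m}) \supset \{0\},$$
the first $h-1$ quotients are isomorphic to the modules $Pw^{jm}/Pw^{(j+1)m}$, $0 \leq j \leq h-2$. Right multiplication by $w^{jm}$ is an injective endomorphism of the left module $P$, so each of them is isomorphic to $P/Pw^m=T(L,m)$. The last quotient has dimension $hLm-(h-1)Lm=Lm$.
\end{proof}

We say that a pair of complex matrices \textbf{represents} a $\calJ$-module when it gives the action of $(v,w)$ in some basis. Matrices are equipped with the usual operator norm.

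\begin{lemma}\label{doubling}
Let $m \geq L$, $h \geq 2$ and $\varepsilon>0$. Let $(V,W)$ represent $T(L,m)$. Then there are a pair $(V',W')$ in $\Mat_{Lm}(\C) \otimes \Mat_{2h}(\C)$ that represents $T(2L,hm)$ and a diagonal projection $p \in \Mat_{2h}(\C)$ of normalized trace $1-1/h$ such that
$$\|V'-V \otimes p\| \leq \varepsilon \quad \text{and} \quad \|W'-W \otimes p\| \leq \varepsilon.$$
\end{lemma}

\begin{proof}
Consider the filtration from Lemma \ref{filtration}. In $2h-2$ of its quotients, choose a basis in which $(v,w)$ acts by $(V,W)$. In the other two, choose a homogeneous basis ordered by non-increasing degree, so that $v$ and $w$ act by strictly upper-triangular matrices. Lift these bases to $T(2L,hm)$, and list them starting from the smallest submodule. We obtain a representing pair
$$(V \otimes p+N,\ W \otimes p+N'),$$
where $p$ marks the $2h-2$ quotients of the first kind.

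Group the basis vectors into consecutive blocks: one block for each quotient of the first kind, and one block for each of the remaining vectors. For this partition, $V \otimes p$ and $W \otimes p$ are block-diagonal, whereas $N$ and $N'$ are strictly block upper-triangular. For $t>0$, let $D_t$ act as the scalar $t^j$ on the $j$-th block. Then $D_t$ commutes with $V \otimes p$ and $W \otimes p$, and both $D_t^{-1}ND_t$ and $D_t^{-1}N'D_t$ tend to $0$ with $t$. It remains to conjugate by $D_t$ for a small enough $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volterra}]
By taking direct sums, we may assume that $\calM$ has a faithful normal tracial state $\tau$. For $k \geq 0$, set
$$L_k:=2^k, \quad h_k:=2^{k+1}, \quad m_k:=h_0h_1\cdots h_{k-1},$$
so that $m_0=1$ and $m_k \geq L_k$. Choose pairwise commuting unital $*$-subalgebras $\calN_k \simeq \Mat_{2h_k}(\C)$ of $\calM$. We identify the algebra generated by $\calN_0,\dots,\calN_{k-1}$ with their tensor product $\Mat_{L_km_k}(\C)$.

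We define by induction a pair $(V_k,W_k)$ in this algebra that represents $T(L_k,m_k)$, starting with $V_0=W_0=0$. Assume that the pairs are defined up to the index $k$. For $1 \leq j \leq k$, let $\delta_j$ be the least non-zero singular value of $V_j$, and set
$$\varepsilon_k:=2^{-k-1}\min(1,\delta_1,\dots,\delta_k).$$
Lemma \ref{doubling} provides the next pair and a projection $p_k \in \calN_k$ such that
$$V_{k+1}=V_kp_k+G_k, \quad W_{k+1}=W_kp_k+H_k, \quad \|G_k\|,\|H_k\| \leq \varepsilon_k, \quad \tau(1-p_k)=2^{-k-1}.$$

The projections $p_k$ commute with one another. Set $q_k:=\bigwedge_{j \geq k} p_j$, so that $\tau(1-q_k) \leq 2^{-k}$. We have
$$V_l=\sum_{j<l} G_j\,p_{j+1}\cdots p_{l-1} \quad \text{and} \quad W_l=\sum_{j<l} H_j\,p_{j+1}\cdots p_{l-1}.$$
Since $\sum_j \varepsilon_j \leq 1$, these operators are contractions, and they converge strongly to the contractions
$$V:=\sum_{j \geq 0} G_j\,q_{j+1} \quad \text{and} \quad W:=\sum_{j \geq 0} H_j\,q_{j+1}$$
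of $\calM$. The product is strongly continuous on bounded sets and $W_lV_l-V_lW_l=V_l^2$ for all $l$. Hence $WV-VW=V^2$.

It remains to prove that $V$ is injective. Let $k \geq 1$. The first $k$ terms of the series that defines $V$ add up to $V_kq_k$, whence
$$\|V-V_kq_k\| \leq \sum_{j \geq k} \varepsilon_j \leq \delta_k/2.$$
The projections $\rs(V_k)$ and $q_k$ commute; let $g_k$ be their product. For every vector $\xi$ in the range of $g_k$,
$$\|V\xi\| \geq \|V_k\xi\|-\tfrac{1}{2}\delta_k\|\xi\| \geq \tfrac{1}{2}\delta_k\|\xi\|.$$
Thus the projection $e$ onto $\Ker V$ satisfies $e \wedge g_k=0$, which yields $\tau(e) \leq \tau(1-g_k)$. All the Jordan blocks of the nilpotent matrix $V_k$ have size $2^k$, so $\tau(1-\rs(V_k))=2^{-k}$. Therefore $\tau(e) \leq 2^{1-k}$ for all $k \geq 1$, and $e=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A \in \calU$, and let $z$ be a non-zero central projection. By $(*)$, it suffices to find a non-zero good projection under $z$. Shrinking $z$, we may assume that $z\calM$ has a faithful normal tracial state. We apply Lemma \ref{dichotomy} to $zA$ in $\calU(z\calM)$.

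In case (a), $zA$ is central. Take $V$ and $W$ in $z\calM$ as in Theorem \ref{volterra}. By \eqref{solution}, we have $zA=[V,-AV^{-1}WV^{-1}]$, with inverses taken in $\calU(z\calM)$. So $z$ is good. In case (b), we get a non-zero central projection $z' \leq z$ such that Lemma \ref{basiclemma} applies to $z'A$ in $\calU(z'\calM)$. So $z'$ is good.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
The condition is necessary because the rings $\calU(\calZ_n)$ are commutative. For the converse, we use $(*)$ again. By Theorem \ref{main}, we may assume that $\calM=\Mat_n(\calZ)$ with $\calZ$ commutative, that $\calM$ has a faithful normal tracial state, and that $A$ has trace zero. We must find a non-zero good projection.

If $A$ is a scalar matrix, then $A=0$. Otherwise $A$ is similar to a matrix with a non-zero off-diagonal entry: if $A$ is diagonal with $a_{ii} \neq a_{jj}$, conjugate it by $1+e_{ij}$. Let $z \in \calZ$ be the support of that entry. By Lemma \ref{hessenberg}, $zA$ is similar over $\calU(z\calZ)$ to a matrix whose first $n-1$ diagonal entries vanish. The last one vanishes too because the trace is zero. By Lemma \ref{range}, $z$ is good.
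\end{proof}

\section{Solutions of moderate growth}

We finish with Theorem \ref{growth}, whose proof is independent of Theorem \ref{volterra}. We tile almost invariant subspaces of the Weyl algebra by smaller ones, and we pass to the limit in the rank metric. This principle is due to Elek \cite{Elek1,Elek2}, who used it to represent amenable algebras in the rank completion of an increasing union of matrix algebras. The bare existence of a solution of \eqref{heis} can be drawn from that principle, although we have not seen this pointed out. What we add in this section is an explicit tiling with a norm estimate.

\begin{proof}[Proof of Theorem \ref{growth}]
Let $\calW$ be the complex algebra with generators $x,y$ and the relation $yx-xy=1$. The monomials $x^ay^b$ form a basis of it, and
\begin{equation}\label{leibniz}
x^ay^b \cdot x^cy^d=\sum_{s \geq 0} s!\binom{b}{s}\binom{c}{s}x^{a+c-s}y^{b+d-s}.
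\end{equation}

\noindent \textbf{Step 1. Truncation.} Let $k \geq 0$ and $L:=2^k$. Let $B_k$ be the span of the monomials with $a,b<L$, which we declare orthonormal. Let $x_k$ and $y_k$ be the operators on $B_k$ obtained by multiplying on the left by $x$ and $y$, and then discarding the monomials that are not in $B_k$. Since $y \cdot x^ay^b=x^ay^{b+1}+ax^{a-1}y^b$, both have norm at most $L$.

Let $B_k^\circ$ be the span of the monomials with $a,b<L-1$. Its codimension in $B_k$ is at most $2^{1-k}\dim B_k$, and
\begin{equation}\label{interior}
\forall g \in B_k^\circ, \quad x_kg=xg, \quad y_kg=yg, \quad (y_kx_k-x_ky_k)g=g.
\end{equation}

\noindent \textbf{Step 2. Tiling.} Let $(\eta_{ij})_{i,j \in \{0,1\}}$ be an orthonormal basis of $\C^4$. By \eqref{leibniz}, we can define a linear map
$$\Phi_k : B_k \otimes \C^4 \longrightarrow B_{k+1}, \qquad g \otimes \eta_{ij} \longmapsto g\,x^{iL}y^{jL}.$$
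To estimate it, identify the two spaces isometrically by matching $x^ay^b \otimes \eta_{ij}$ with $x^{a+iL}y^{b+jL}$. Then \eqref{leibniz} gives $\Phi_k=1+\sum_{s \geq 1} N_s$, where $N_s$ lowers both exponents of a monomial by $s$ and multiplies it by a number between $0$ and $L^{2s}/s!$. In particular $\|N_s\| \leq L^{2s}/s!$. Let $D$ multiply each monomial $x^ay^b$ of $B_{k+1}$ by $(4L^2)^b$. Then $DN_sD^{-1}=(4L^2)^{-s}N_s$, so
$$\|D\Phi_kD^{-1}-1\| \leq e^{1/4}-1<\tfrac{1}{2}\cdot$$
Hence $\Phi_k$ is invertible, and
\begin{equation}\label{phibound}
\|\Phi_k^{\pm 1}\| \leq 2\,\|D\|\,\|D^{-1}\| \leq 2\,(2L)^{4L}.
\end{equation}

Let $g \in B_k^\circ$. By \eqref{interior}, we have $\Phi_k(x_kg \otimes \eta_{ij})=x\,\Phi_k(g \otimes \eta_{ij})$. This element lies in $B_{k+1}$, so it equals $x_{k+1}\Phi_k(g \otimes \eta_{ij})$. Thus $\Phi_k^{-1}x_{k+1}\Phi_k$ and $x_k \otimes 1$ agree on $B_k^\circ \otimes \C^4$. The same holds with $y$ in place of $x$.

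\vskip 2mm
\noindent \textbf{Step 3. Passage to the limit.} Define isomorphisms $\Psi_k : (\C^4)^{\otimes k} \to B_k$ by $\Psi_0:=1$ and $\Psi_{k+1}:=\Phi_k(\Psi_k \otimes 1)$. Using pairwise commuting unital copies of $\Mat_4(\C)$ in $\calM$, we view
$$X_k:=\Psi_k^{-1}y_k\Psi_k \quad \text{and} \quad Y_k:=\Psi_k^{-1}x_k\Psi_k$$
as elements of $\calM$. By \eqref{phibound}, there is an absolute constant $C_0$ such that
$$\max(\|X_k\|,\|Y_k\|) \leq 2^{C_0k2^k}.$$
By Steps 1 and 2, each of $X_{k+1}-X_k$, $Y_{k+1}-Y_k$ and $[X_k,Y_k]-1$ has rank at most $2^{1-k}$. Hence the two sequences have limits $X$ and $Y$ in the rank metric, with
$$[X,Y]=1, \quad \rk(X-X_k) \leq 2^{2-k}, \quad \rk(Y-Y_k) \leq 2^{2-k}.$$

Let $t \in (0,1)$, and choose $k$ such that $2^{2-k} \leq t<2^{3-k}$. Taking $e:=1-\rs(X-X_k)$ in the definition of $\mu_t$, we find $\mu_t(X) \leq \|X_k\|$. Likewise $\mu_t(Y) \leq \|Y_k\|$. As $2^k<8/t$ and $k<3\log_2(2/t)$, the announced bound holds with $C:=24\,C_0$. Finally, for $0<p<1$, the formula for the trace in terms of singular numbers \cite[Corollary 2.8]{FK} gives
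$$\tau\bigl((\log^+|X|)^p\bigr)=\int_0^1 \bigl(\log^+\mu_t(X)\bigr)^p\,dt \leq \int_0^1 \Bigl(\frac{C}{t}\log\frac{2}{t}\Bigr)^p dt<\infty,$$
and the same goes for $Y$.
\end{proof}

\end{document}
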